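# The exact large deviation rate for cusp excursions of Teichmüller geodesics from every translation surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Athreya proved that the Teichmüller geodesic in a random direction from any translation surface is exponentially unlikely to spend a given proportion of its time outside a large compact set. We determine the exponential rate asymptotically as the compact set grows, for every surface and for deviations on both sides of the mean. The rate function is explicit and depends on the surface only through one Siegel–Veech constant. We also obtain a compound Poisson limit law, an extreme value law, and a Hensley-type formula for the Hausdorff dimension of bounded directions.

## 1. Introduction

Let $\mathcal H$ be a stratum of unit-area translation surfaces of genus at least 2. As in [At], quadratic differentials are covered by passing to the orientation double cover. Put
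$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},\quad h_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad \check h_u=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
Let $\ell(x)\le2$ be the length of the shortest saddle connection of $x$. The sets $\{\ell\ge\varepsilon\}$ are compact and exhaust $\mathcal H$. Let $\nu$ be the uniform probability measure on directions. For $q\in\mathcal H$ define the occupation time
$$O_{\varepsilon,T}(\theta)=\big|\{t\in[0,T]:\ell(g_tr_\theta q)<\varepsilon\}\big|.$$

### Previous results

Athreya's main theorem [At, Theorem 1.1] gives exponential bounds for the probability of missing a large compact set throughout $[0,T]$ or $[S,S+T]$. It also states that for every $q$ and $\lambda\in(0,1)$ there are $\varepsilon>0$ and an unspecified $\gamma<1$ with
$$\nu\{O_{\varepsilon,T}>\lambda T\}\le\gamma^T\quad\text{for large }T.\tag{1.1}$$

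The strongest later results that I know are the following.

* Chaika and Eskin [CE] proved the law of large numbers for every $q$.
* Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik [A+] proved that directions with deviating Birkhoff averages have dimension less than 1, using exponential bounds with unspecified rates. They also proved that directions divergent on average have dimension at most $1/2$, which is sharp [AM]. For *fixed* $\lambda$ and $\varepsilon\to0$, the method of [A+] and [KKLM] gives $\gamma=e^{-\lambda+o(1)}$. I regard that case as known.
* There are related upper bounds for a Masur–Veech random initial surface [AB] and for closed geodesics [EMR]. Gadre [Ga] related typical excursion statistics to Siegel–Veech constants.
* Poisson laws for cusp excursions are known on hyperbolic manifolds [DFL].
* The first-order asymptotics of the dimension of $\varepsilon$-badly approximable points is known for real numbers [He], linear forms [Si] and Fuchsian lattices [Ma]. For general translation surfaces, [MTW] gives upper and lower bounds that do not match.

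### New results

Let $\mathrm{Hol}(x)\subset\mathbb R^2$ be the set of holonomy vectors of saddle connections of $x$. Let $D(x)$ consist of those $v\in \mathrm{Hol}(x)$ that are shortest among the vectors of $\mathrm{Hol}(x)$ parallel to $v$. Let $\mathcal M=\overline{SL_2(\mathbb R)q}$, with its affine probability measure $\mu$. Define the Siegel–Veech constant $c=c(\mathcal M)>0$ by
$$\int_{\mathcal M}\sum_{v\in D(x)}\psi(v)\,d\mu(x)=c\int_{\mathbb R^2}\psi .\tag{1.2}$$

Let $L$ be a random variable with $\mathbb P(L>t)=1/\cosh t$ for $t\geq 0$. For $s<1$ and $z\in\mathbb R$ put
$$\Lambda(s)=\mathbb Ee^{sL}-1=s\int_0^\infty\frac{e^{st}}{\cosh t}\,dt,\qquad I(z)=\sup_{s<1}\,\big(sz-\Lambda(s)\big).$$
In exponential moments we also allow $s=-\infty$. Then $e^{sy}$ means $\mathbf 1_{y=0}$, and $\Lambda(-\infty)=-1$.

The function $I$ vanishes only at $\mathbb EL=\pi/2$, and $I(0)=1$. Since $\Lambda(s)=2/(1-s)+O(1)$ on $[0,1)$, we have $I(z)=z-2\sqrt{2z}+O(1)$ as $z\to\infty$.

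**Theorem A.** *For every $q\in\mathcal H$ and every $s\in[-\infty,1)$,*
$$\log\int e^{sO_{\varepsilon,T}}\,d\nu=c\,\Lambda(s)\,\varepsilon^2T+o(1+\varepsilon^2T)\qquad(\varepsilon\to0),$$
*uniformly in $T\ge0$.*

**Corollary B (exact rates).** *Let $q\in\mathcal H$.*

1. *If $\varepsilon\to0$ and $\varepsilon^2T\to\infty$ in any manner, then $O_{\varepsilon,T}/(c\varepsilon^2T)$ satisfies the full large deviation principle with speed $c\varepsilon^2T$ and rate function $I$.*
2. *Let $\mathcal R^-(\varepsilon,\lambda)$ and $\mathcal R^+(\varepsilon,\lambda)$ be the lower and upper limits of $-\frac1T\log\nu\{O_{\varepsilon,T}>\lambda T\}$ as $T\to\infty$. For each $z_0>\pi/2$,*
$$\mathcal R^\pm(\varepsilon,\lambda)=(1+o(1))\;c\varepsilon^2\,I\!\Big(\frac{\lambda}{c\varepsilon^2}\Big)\qquad(\varepsilon\to0),$$
*uniformly for $z_0c\varepsilon^2\le\lambda<1$.*

Part 2 identifies the best exponent in (1.1) for all $\lambda$ down to any fixed factor above the typical proportion $\frac\pi2c\varepsilon^2$.

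**Corollary C (limit laws and dimension).** *Let $q\in\mathcal H$.*

1. *If $\varepsilon\to0$ and $\varepsilon^2T\to a<\infty$, then $O_{\varepsilon,T}$ converges in law to a sum of $\mathrm{Poisson}(ca)$ many independent copies of $L$.*
2. *For $a>0$, $\ \nu\{T\min_{0\le t\le T}\ell(g_tr_\theta q)^2\ge a\}\to e^{-ca}$ as $T\to\infty$.*
3. *The set $\mathrm{Bad}(q,\varepsilon)=\{\theta:\ell(g_tr_\theta q)\ge\varepsilon\text{ for all }t\ge0\}$ satisfies*
$$\dim_H\mathrm{Bad}(q,\varepsilon)=1-\tfrac c2\,\varepsilon^2+o(\varepsilon^2).$$

As a check on the constant, the torus has $c=6/\pi^2$, and a bound $n$ on partial quotients corresponds to $\varepsilon^2\sim2/n$. The last formula then reads $1-6/(\pi^2n)+o(1/n)$, which is Hensley's.

One ingredient is a bound that is uniform over the stratum.

**Theorem D.** *For $s\in(0,1)$ there is $C=C(\mathcal H,s)$ such that for all $q\in\mathcal H$, $\varepsilon\in(0,1]$ and $S,T\ge0$,*
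$$\int \exp\Big(s\,\big|\{t\in[S,S+T]:\ell(g_tr_\theta q)<\varepsilon\}\big|\Big)\,d\nu\le C\Big(1+\frac{\varepsilon^2}{\ell(q)^2}\Big)e^{C\varepsilon^2T}.$$

By Markov's inequality this contains all three parts of Athreya's theorem, with constants independent of $S$.

The error term in Theorem A is ineffective, because the proof uses measure classification. I do not claim a large deviation principle for a fixed $\varepsilon$.

**Method.** Section 3 proves Theorem D by combining a Margulis function, as in [EM, At], with a quadratic hitting estimate. Sections 4 and 5 compute the law of the occupation time in a block of length $a/\varepsilon^2$, for small $a$. The main point is that excursions do not cluster, although arbitrarily many saddle connections can be short at once. Only time-averaged equidistribution is needed, and no mixing estimate. Section 6 multiplies the blocks together, using the Margulis functions of [EMM] to control visits near smaller orbit closures.

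## 2. Preliminaries

Write $N(x,R)=\#\{v\in\mathrm{Hol}(x):|v|\le R\}$. We use three published results.

**(Q1)** [EM, Theorem 5.1] For $\beta>1$ and $R_0>0$ there is $C$ such that
$$N(x,R)\le C\,(R/\ell(x))^\beta\qquad(x\in\mathcal H,\ 0<R\le R_0).$$

The statement for one $R_0$ implies it for all $R_0$, because a disc is covered by finitely many $SL_2(\mathbb R)$-images of any smaller disc. Summing dyadically with $\beta<p$ gives
$$\sum_{v\in\mathrm{Hol}(x),\,|v|\le R_0}|v|^{-p}\le C_{p,R_0}\,\ell(x)^{-p}\qquad(p>1).\tag{2.1}$$

**(Q2)** [EMi], [EMM, Theorem 2.1 and Proposition 2.16] Orbit closures are affine invariant submanifolds, and there are only countably many of these. In period coordinates, each is locally the unit-area part of a finite union of linear subspaces of equal dimension, and its affine measure is in the Lebesgue class. Every probability measure invariant under all $g_t$ and $h_u$ is a convex combination of affine measures.

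**(Q3)** [EMM, Proposition 2.13] For each affine invariant submanifold $\mathcal N$ there is $f_{\mathcal N}:\mathcal H\to[1,\infty]$ with the following properties.

* It is infinite exactly on $\mathcal N$, and each $\overline{\{f_{\mathcal N}\le A\}}$ is compact and disjoint from $\mathcal N$.
* $f_{\mathcal N}(gx)\le Cf_{\mathcal N}(x)$ for $g$ in any given compact set.
* There is $C'$ such that for each $\delta>0$, all sufficiently large $t$ and all $x$, we have $\int f_{\mathcal N}(g_tr_\theta x)\,d\nu\le\delta f_{\mathcal N}(x)+C'$.

### Horocycle arcs

We mostly work with horocycle arcs. They are related to circles by
$$g_tr_\varphi=\check h_{-e^{-2t}\tan\varphi}\;g_{t+\log\cos\varphi}\;h_{\tan\varphi}\qquad(0\le\varphi\le\pi/4).\tag{2.2}$$
The symbols $\mathbb P_x,\mathbb E_x$ refer to the trajectory $g_th_ux$ with $u$ uniform in $[0,1)$. Put
$$Y_{\varepsilon,T}=Y_{\varepsilon,T}(x,u)=|\{t\in[0,T]:\ell(g_th_ux)<\varepsilon\}|.$$

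For an integer $b\ge2$ let $\tau=\frac12\log b$, $u_n=b^{-n}\lfloor b^nu\rfloor$ and $X_n=g_{n\tau}h_{u_n}x$. Since $g_th_u=h_{e^{2t}u}g_t$, the sequence $(X_n)$ is a Markov chain with transition operator
$$Pf(x)=\frac1b\sum_{j=0}^{b-1}f(g_\tau h_{j/b}x).$$
Moreover $g_{n\tau}h_ux=h_wX_n$ for some $w\in[0,1)$.

### A single vector

For $v=(\alpha,y)$ with $y\ne0$, put $\xi=-\alpha/y$. Then
$$|g_th_uv|^2=y^2\big(e^{2t}(u-\xi)^2+e^{-2t}\big).\tag{2.3}$$
Suppose $y>0$, and let $\Delta_v(u)=\{t\in\mathbb R:|g_th_uv|<\varepsilon\}$. The following facts are immediate from (2.3).

* **(V1)** $\Delta_v(u)$ is an interval. It is nonempty exactly when $u$ lies in the open interval $J_v$ with centre $\xi$ and length $\varepsilon^2/y^2$.
* **(V2)** Its length is $\operatorname{arccosh}\big(\varepsilon^2/(2y^2|u-\xi|)\big)$. For $u$ uniform in $J_v$, this length has the law of $L$.
* **(V3)** Its left endpoint lies in $[\log(y/\varepsilon),\log(\sqrt2y/\varepsilon)]$.

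We also use the following, for arbitrary $v=(\alpha,y)$.

* **(V4)** Suppose $|g_th_uv|<\varepsilon$ with $t\ge0$ and $u\in[0,1]$. Then $|v|\le2e^t\varepsilon$ and $|v|\le\varepsilon+2|y|$. In particular $|y|\ge|v|/3$ if $|v|\ge10\varepsilon$.

The next two lemmas are variants of estimates in [EM, At, Do].

**Lemma 1.** (a) *For $1<p<2$ and $t\ge0$,*
$$\mathbb E_x\,\ell(g_th_ux)^{-p}\le C_p\,e^{-(2-p)t}\ell(x)^{-p}+(2e^t)^p.$$
(b) *Let $f$ be $\ell^{-3/2}$ or some $f_{\mathcal N}$, and let $J$ be a bounded interval. There are $\kappa,C>0$ such that*
$$\int_Jf(g_th_ux)\,du\le Ce^{-\kappa t}f(x)+C\qquad(x\in\mathcal H,\ t\ge0).$$

*Proof.* (a) We claim that $\int_0^1|g_th_uv|^{-p}du\le C_pe^{-(2-p)t}|v|^{-p}$. If $|y|\le|v|/4$, this follows from $|g_th_uv|\ge e^t|v|/2$. Otherwise use (2.3): the integral over all $u\in\mathbb R$ equals $|y|^{-p}e^{-(2-p)t}\int(1+z^2)^{-p/2}dz$.

Sum the claim over $|v|\le1$ using (2.1). The vectors with $|v|>1$ satisfy $|g_th_uv|\ge e^{-t}/2$, which gives the last term.

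(b) By bounded distortion and (2.2),
$$Pf(x)\le C\,\mathbb E_xf(g_\tau h_ux)\le C'\int f(g_\tau r_\theta x)\,d\nu,$$
with constants independent of $b$. So (a) or (Q3) gives $Pf\le f/2+C$ for some large $b$. Hence $P^nf\le2^{-n}f+2C$. Bounded distortion extends this to all $t$ and to any bounded $J$. ∎

**Lemma 2.** *There are $\beta\in(1,2)$ and $C$, depending only on $\mathcal H$, such that for $R\ge\varepsilon>0$ and $T\ge0$,*
$$\mathbb P_x\big\{\exists v\in\mathrm{Hol}(x),\ \exists t\in[0,T]:\ |v|\ge R,\ |g_th_uv|<\varepsilon\big\}\le C\varepsilon^2(T+1)+C\frac{\varepsilon^2}{R^2}\Big(\frac R{\ell(x)}\Big)^\beta .$$

*Proof.* We first show that for all $R>0$,
$$N(x,R)\le C\big(R^2+(R/\ell(x))^\beta\big).\tag{2.4}$$
Let $R\ge2$, and consider $v\in\mathrm{Hol}(x)$ with $|\alpha|\le y$ and $R/2<y\le R$. By (2.3), $|g_{\log R}h_uv|\le2$ whenever $|u-\xi|\le R^{-2}$. By (Q1) and Lemma 1(b), the number of such $v$ is at most
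$$R^2\int_{-2}^2N(g_{\log R}h_ux,2)\,du\le C\big(R^{2-\kappa}\ell(x)^{-3/2}+R^2\big).$$
We may assume $\kappa\le1/2$. Take $\beta=2-\kappa$ and sum over dyadic scales and the four quarter-turns of $x$. Vectors of bounded length are covered by (Q1). This proves (2.4).

By (V1) and (V4), a given $v$ becomes $\varepsilon$-short during $[0,T]$ with probability at most $100\varepsilon^2/|v|^2$, and only if $|v|\le2\varepsilon e^T$. Sum over the shells $2^jR\le|v|<2^{j+1}R$ using (2.4). Since $R\ge\varepsilon$, there are $O(T+1)$ relevant shells. The second term of (2.4) contributes a convergent geometric series. ∎

### Discretising the occupation time

Put $\vartheta=1+1/b$ and
$$\chi_\varepsilon(x)=|\{t\in[-2\tau,-\tau):\ell(g_tx)<\varepsilon\}|,\qquad S_n=S_n^\varepsilon=\sum_{k=0}^{n-1}\chi_\varepsilon(X_k).$$
Then $0\le\chi_\varepsilon\le\tau$, and $\chi_\varepsilon=0$ where $\ell\ge b\varepsilon$.

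For $t\in[(k-2)\tau,(k-1)\tau)$ we have $g_th_ux=h_wg_{t-k\tau}X_k$ with $0\le w\le1/b$. Hence
$$\vartheta^{-1}\le \ell(g_th_ux)/\ell(g_{t-k\tau}X_k)\le\vartheta.\tag{2.5}$$
For $n\ge2$ it follows that
$$Y_{\varepsilon/\vartheta,\,(n-2)\tau}\le S_n^\varepsilon\le Y_{\vartheta\varepsilon,\,(n-2)\tau}.\tag{2.6}$$
The first inequality always holds. The second holds if $\ell(x)\ge4b\varepsilon$, since negative times then contribute nothing.

## 3. Uniform exponential moments

Fix $\sigma\in(0,1)$ and put $p=1+(1-\sigma)/2$, so that $1<p<3/2$ and $2-p>\sigma$. Let $\rho=b\varepsilon$ and define
$$U=(\rho/\ell)^p,\qquad Qf=e^{\sigma\chi_\varepsilon}Pf .$$
Thus $Q^nf(x)=\mathbb E_x[e^{\sigma S_n}f(X_n)]$.

**Proposition 3.** *For each $b\ge b_0(\sigma)$ there is $C=C(\mathcal H,\sigma,b)$ such that, whenever $\rho\le1$,*
$$Q^n1\le(1+CU)\,e^{C\varepsilon+C\varepsilon^2n}\quad(n\ge0),\qquad\quad Q^nU\le C\varepsilon\, e^{C\varepsilon^2n}(1+U)\quad(n\ge1/\rho).$$

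*Proof.* By Lemma 1(a) and $\rho^p\le\rho$, for large $b$ we have
$$PU\le\tfrac12e^{-\sigma\tau}U+C\rho.\tag{3.1}$$
Since $U\ge1$ wherever $\chi_\varepsilon\neq0$, we get
$$Q1\le1+e^\tau U,\qquad QU\le U/2+C\rho.$$
Therefore $Q(1+2e^\tau U)\le(1+C\rho)(1+2e^\tau U)$. Put $n_1=\lceil1/\rho\rceil$. Iterating gives
$$Q^n(1+U)\le C(1+U)\qquad(n\le n_1).\tag{3.2}$$
From $Q^{n+1}U\le\frac12Q^nU+C\rho\, Q^n1$ and $2^{-n_1}\le\rho$ we then obtain
$$Q^{n_1}U\le C\rho(1+U).\tag{3.3}$$

Next we claim that for some $C_1\ge1$,
$$Q^n1\le1+C_1\rho+C_1U\qquad(n\le n_1).\tag{3.4}$$
If $\ell(x)<2\rho$, then $U(x)\ge1/4$ and (3.2) suffices.

Suppose $\ell(x)\ge2\rho$. Then $S_n=0$ unless $\ell(X_k)<\rho$ for some $k<n_1$, and in that case $\ell(g_{k\tau}h_ux)<2\rho$. Apply Lemma 2 with $2\rho$ in place of $\varepsilon$ and with $R=\ell(x)$. The event has probability at most
$$C\rho^2n_1+C(\rho/\ell(x))^2\le C(\rho+U(x)).$$
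At the first such $k$ we have $\ell(X_k)\ge\rho e^{-\tau}/2$, so $U(X_k)\le C$. By the Markov property and (3.2), the conditional expectation of $e^{\sigma S_n}$ on this event is at most $C$. This proves (3.4).

Let $V=1+C_1U$. By (3.3) and (3.4), $Q^{n_1}V\le(1+C\rho)V$. Write $n=kn_1+j$ with $0\le j<n_1$, so that $k\le\rho n$. Then (3.4) gives $Q^n1\le(1+C\rho)^{k+1}V$, which is the first assertion.

Likewise (3.2) gives $Q^nV\le C(1+C\rho)^kV$. For $n\ge n_1$, (3.3) gives $Q^nU\le C\rho\,Q^{n-n_1}V$, and the second assertion follows. ∎

Take $b=b_0(\sigma)$ and use the first inequality of (2.6). For $\varepsilon\le\varepsilon_0(\sigma)$ and all $x$ and $T$, we obtain
$$\mathbb E_xe^{\sigma Y_{\varepsilon,T}}\le\big(1+C(\varepsilon/\ell(x))^p\big)\,e^{C\varepsilon+C\varepsilon^2T},\qquad C=C(\mathcal H,\sigma).\tag{3.5}$$

**Proof of Theorem D.** Take $\sigma=s$ and $b=b_0(s)$. We may assume that $\varepsilon$ is small, since otherwise $e^{sT}\le e^{C\varepsilon^2T}$.

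By (2.5), the occupation time of $g_th_ux$ during $[S,S+T]$ is at most
$$\sum_{k=n_0}^{n_0+n-1}\chi_{\vartheta\varepsilon}(X_k),\qquad n_0=\lfloor S/\tau\rfloor,\quad n=\lceil T/\tau\rceil+3.$$
Apply Proposition 3 at $X_{n_0}$, with $\vartheta\varepsilon$ in place of $\varepsilon$. By (3.1), $P^{n_0}U\le U+C$. Since $p<2$, this gives the stated bound for horocycle arcs.

Finally cut the circle into eight equal arcs. By (2.2), $\ell(g_tr_\varphi x)<\varepsilon$ implies $\ell(g_th_{\tan\varphi}x)<3\varepsilon$ for $0\le\varphi\le\pi/4$. Substituting $u=\tan\varphi$ on each arc finishes the proof. ∎

## 4. Counting from a varying base point

Fix $q,\mathcal M,\mu$. List the affine invariant submanifolds properly contained in $\mathcal M$ as $\mathcal N_1,\mathcal N_2,\dots$. The list may be finite or empty. Put $f_0=\ell^{-3/2}$ and $f_j=f_{\mathcal N_j}$.

For $a>0$, call a sequence $(x_i,\varepsilon_i,T_i)$ with $x_i\in\mathcal M$ **$a$-admissible** if
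$$\varepsilon_i\to0,\qquad\varepsilon_i^2T_i\to a,\qquad\limsup_i\varepsilon_i^{1/2}f_j(x_i)<\infty\ \text{ for every }j.$$
In this section and the next, limits are taken along such a sequence, and we drop the index $i$. Note that $\ell(x)\ge C^{-1}\varepsilon^{1/3}$. Hence
$$\varepsilon/\ell(x)\to0,\qquad \ell(x)^{-2}=o(T).\tag{4.1}$$

**Lemma 4.** *Let $J$ be a bounded interval of positive length and let $T'/T\to1$. Let $\omega$ be the law of $g_th_ux$ for $(t,u)$ uniform in $[0,T']\times J$. Then $\omega\to\mu$ weakly, and $\int\ell^{-3/2}d\omega$ stays bounded.*

*Proof.* We follow [EMM, §3]. By Lemma 1(b), $\int f_j\,d\omega\le C_j(f_j(x)/T'+1)$, which is eventually bounded for each $j$. The case $j=0$ gives tightness.

For $j\ge1$, the complement of $\overline{\{f_j\le A\}}$ is an open neighbourhood of $\mathcal N_j$ of $\omega$-measure $O(1/A)$. So every limit measure gives $\mathcal N_j$ mass zero.

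Every limit is supported on $\mathcal M$ and is $g_t$-invariant. It is also $h_w$-invariant, because $h_wg_th_u=g_th_{u+e^{-2t}w}$. By (Q2) it equals $\mu$. ∎

Taking $x_i=q$ shows that $\ell^{-3/2}\in L^1(\mu)$. By (Q1), the left side of (1.2) therefore defines a nonzero $SL_2(\mathbb R)$-invariant Radon measure on $\mathbb R^2\setminus\{0\}$. Such a measure is a multiple of Lebesgue measure. This is Veech's argument [Ve], and it shows that $c$ is well defined and positive.

Fix a continuous $\psi\ge0$ supported in $[-1,1]\times[1,2]$ with $\int\psi=1$, and put $\widehat\psi(x)=\sum_{v\in D(x)}\psi(gv)|_{g=\mathrm{id}}=\sum_{v\in D(x)}\psi(v)$. Let $\Omega(R,\eta)$ be the closure of the set of surfaces in $\mathcal M$ having holonomy vectors $v,w$ with
$$|v|,|w|\le R,\qquad 0<|v\wedge w|\le\eta.$$

**Lemma 5.** *The restriction of $\widehat\psi$ to $\mathcal M$ is continuous $\mu$-almost everywhere. For each $R$, $\mu(\Omega(R,\eta))\to0$ as $\eta\to0$.*

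*Proof.* Call $z\in\mathcal M$ regular if two conditions hold. First, $\mathcal M$ is a single linear piece in a period chart near $z$. Second, any two relative homology classes with parallel periods at $z$ have parallel periods throughout that piece.

The wedge product of two periods is a homogeneous real polynomial on a linear piece. It vanishes either identically or on a null set. So almost every $z$ is regular.

Let $z$ be regular and let $z_k\to z$ in $\mathcal M$. Each saddle connection of $z$ continues to one of $z_k$ for large $k$. Conversely, let $e'_k$ be saddle connections of $z_k$ of bounded length. Identify $z_k$ with $z$ by piecewise affine maps whose derivatives tend to the identity. Along a subsequence, $e'_k$ converges uniformly to a concatenation $e_1\cdots e_n$ of saddle connections of $z$, all pointing in the same direction. For large $k$, it is homotopic to this concatenation with fixed endpoints.

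By regularity, the continuations of the $e_j$ to $z_k$ still point in a common direction. Their concatenation is thus a geodesic, since its angles are odd multiples of $\pi$. The flat metric is nonpositively curved, so this geodesic equals $e'_k$. This forces $n=1$.

Hence, near $z$ in $\mathcal M$, all saddle connections of bounded length are continuations of a fixed finite set of saddle connections of $z$. Their partition into parallel classes is locally constant. The shortest vectors of each class vary continuously, so $\widehat\psi$ is continuous at $z$. The nonzero wedge products are locally bounded below, so $z\notin\bigcap_{\eta>0}\Omega(R,\eta)$. ∎

By (Q1), $\widehat\psi\le C\ell^{-5/4}$. So $\widehat\psi$ is bounded in $L^{6/5}(\omega)$, and hence uniformly integrable. Lemmas 4 and 5, (1.2) and Hölder's inequality give
$$\int\widehat\psi\,d\omega\to c,\qquad\limsup\int_{\Omega(R,\eta)}\widehat\psi\,d\omega\le C\mu(\Omega(R,\eta))^{1/6}.\tag{4.2}$$

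Let $D^+$ be the set of $v\in D(x)$ with $y>0$. We write $y_v,\xi_v$ for the quantities $y,\xi$ of Section 2.

For $v\in D^+$, let $u_v$ be the left endpoint of $J_v$ and put
$$x_v=g_{\log(y_v/\varepsilon)}h_{u_v}x .$$
On $x_v$ the vector $v$ has become $(-\varepsilon/2,\varepsilon)$. For $R\ge2$, call $v$ **$R$-crowded** if $x_v$ has a holonomy vector of length at most $R\varepsilon$ that is not parallel to $(-\varepsilon/2,\varepsilon)$.

**Lemma 6.** *For $J$ and $T'$ as in Lemma 4,*
$$\sum_{v\in D^+:\ \xi_v\in J,\ y_v\le e^{T'}}y_v^{-2}=(c|J|+o(1))\,T.$$
*For each fixed $R$, the $R$-crowded vectors contribute $o(T)$ to this sum.*

*Proof.* The map $(t,u)\mapsto g_th_uv$ is a diffeomorphism onto the upper half-plane, with Jacobian $y_v^2$. Hence
$$\iint\psi(g_th_uv)\,dt\,du=y_v^{-2}.\tag{4.3}$$
The integrand vanishes unless $\log(y_v/2)\le t\le\log y_v$ and $|u-\xi_v|\le2/y_v^2$.

Fix a large $A$. By (2.1) and (4.1), the vectors with $y_v\le A$ and $\xi_v$ in a fixed bounded set contribute $O_A(\ell(x)^{-2})=o(T)$. Let $J^+$ and $J^-$ be $J$ enlarged and shrunk by $2/A^2$ at each end. By (4.3), the sum lies, up to $o(T)$, between
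$$\int_0^{T'-1}\!\!\int_{J^-}\widehat\psi(g_th_ux)\,du\,dt\qquad\text{and}\qquad\int_0^{T'}\!\!\int_{J^+}\widehat\psi(g_th_ux)\,du\,dt.$$
Apply (4.2) and let $A\to\infty$. This proves the first claim.

Now let $v$ be $R$-crowded, with witness $w$. Then $0<|v\wedge w|\le2R\varepsilon^2$. On the surface
$$g_{\log y_v}h_{\xi_v}x=g_{\log\varepsilon}h_{1/2}\,x_v,$$
the vector $v$ is $(0,1)$ and $w$ has length at most $2R$.

If $g_th_uv\in\operatorname{supp}\psi$, then $g_th_ux$ is the image of this surface under an upper triangular matrix of determinant one whose second column lies in $[-1,1]\times[1,2]$. That matrix has norm at most 3. So for any fixed $\eta$, we have $g_th_ux\in\Omega(6R,\eta)$ once $\varepsilon$ is small.

By (4.3) and (4.2), the crowded vectors contribute at most $\big(C\mu(\Omega(6R,\eta))^{1/6}+o(1)\big)T$. Let $\eta\to0$ and use Lemma 5. ∎

## 5. One block

**Proposition 7.** *Given $s\in[-\infty,1)$ and $\eta>0$, there is $a_0>0$ such that for every $a\le a_0$ and every $a$-admissible sequence,*
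$$\limsup\big|\mathbb E_xe^{sY_{\varepsilon,T}}-1-ca\Lambda(s)\big|\le\eta a.$$

*Proof.* Assume $a\le1$. The constants $C$ below are independent of $a$ and of the sequence.

Write $Y=Y_{\varepsilon,T}$. For $v\in D^+$ put $Y_v=|\Delta_v(u)\cap[0,T]|$. Call $v$ *active* at $u$ if $Y_v>0$, and let $Z$ be the number of active vectors.

A shortest holonomy vector always belongs to $D$, and by (4.1) no horizontal vector becomes $\varepsilon$-short at a time $t\ge0$. So $Y$ is the measure of $\bigcup_{v\in D^+}\Delta_v(u)\cap[0,T]$.

By (V1), (V3), (V4) and (4.1), a vector that is active for some $u\in[0,1)$ satisfies
$$\varepsilon<\ell(x)/3\le y_v\le e^T,\qquad\operatorname{dist}(\xi_v,[0,1])\le 9\varepsilon^2/\ell(x)^2=o(1).\tag{5.1}$$

*Step 1: intensity.* We claim that for every bounded Borel function $\phi$,
$$\mathbb E_x\sum_{v\text{ active}}\phi(Y_v)\to ca\,\mathbb E\phi(L).\tag{5.2}$$
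Consider the measure $\mathbb E_x\sum_{v\text{ active}}\delta_{Y_v}$. By (V1), (5.1) and Lemma 6, its total mass is at most $ca+o(1)$.

Fix $\delta\in(0,1/2)$, and consider the vectors with $\xi_v\in[\delta,1-\delta]$ and $y_v\le\varepsilon^2e^T$. They have $y_v\ge\ell(x)/\sqrt2$, so eventually $J_v\subset[0,1)$ for all of them. By (V3), for $u\in J_v$ the interval $\Delta_v(u)$ starts in $[0,T-\log(1/\varepsilon)+1]$. So $Y_v=|\Delta_v(u)|$ whenever $|\Delta_v(u)|\le\log(1/\varepsilon)-1$.

Apply (V2) and Lemma 6 with $T'=T+2\log\varepsilon$. Our measure dominates $ca(1-2\delta)+o(1)$ times the law of $L$ restricted to $[0,\log(1/\varepsilon)-1]$. Since $\delta$ is arbitrary, it converges in total variation to $ca$ times the law of $L$. This proves (5.2).

*Step 2: no clustering.* We claim that
$$\limsup\mathbb E_x(Z-1)_+\le Ca^2.\tag{5.3}$$
For $v\in D^+$, let $E_v\subset J_v$ be the set of $u\in[0,1)$ at which both $v$ and some other $w\in D^+$ with $y_w\ge y_v$ are active. Then $(Z-1)_+\le\sum_v\mathbf 1_{E_v}$.

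Suppose that $v$ satisfies (5.1) and is not $R$-crowded. Since $v$ is shortest in its direction, $\ell(x_v)\ge\varepsilon$. Parametrise $J_v$ by $u=u_v+|J_v|u'$ with $u'\in(0,1)$. Then
$$g_{t'+\log(y_v/\varepsilon)}h_ux=g_{t'}h_{u'}x_v .$$

Let $u\in E_v$, with $w$ as above. The vector $w$ is not parallel to $v$, so its length on $x_v$ exceeds $R\varepsilon$. By (V3) and $y_w\ge y_v>\varepsilon$, it is $\varepsilon$-short at some $t'\in[0,T]$. Lemma 2, applied to $x_v$ with radius $R\varepsilon$, gives
$$|E_v|\le C\big(\varepsilon^2(T+1)+R^{\beta-2}\big)\,|J_v|.$$

For crowded $v$ we use $|E_v|\le|J_v|$. Recall that $|J_v|=\varepsilon^2y_v^{-2}$. Summing by both parts of Lemma 6, with $J=[-1,2]$, gives
$$\limsup\mathbb E_x(Z-1)_+\le Ca\,(a+R^{\beta-2}).$$
Let $R\to\infty$ to obtain (5.3).

*Step 3: conclusion.* Let $\phi$ be bounded with $\phi(0)=0$. On $\{Z\le1\}$ we have $\phi(Y)=\sum_{v\text{ active}}\phi(Y_v)$. In general the two sides differ by at most $3\|\phi\|_\infty(Z-1)_+$. So
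$$\limsup|\mathbb E_x\phi(Y)-ca\,\mathbb E\phi(L)|\le C\|\phi\|_\infty a^2.$$
For $s\le0$, take $\phi(y)=e^{sy}-1$, and the proof is complete.

For $0<s<1$, fix $\sigma\in(s,1)$ and take $\phi(y)=e^{s\min(y,A)}-1$. Then
$$0\le e^{sy}-1-\phi(y)\le\delta_A(e^{\sigma y}-1)\qquad(y\ge0),$$
where $\delta_A\to0$ as $A\to\infty$. By (3.5) and (4.1), $\limsup\mathbb E_x(e^{\sigma Y}-1)\le Ca$. Also $\mathbb Ee^{\sigma L}<\infty$. The total error is therefore at most $Ce^{A}a^2+C\delta_Aa$. Choose $A$ large and then $a_0$ small. ∎

## 6. Proof of Theorem A

Fix $s\in[-\infty,1)$ and $\eta\in(0,1)$, and write $\Lambda=\Lambda(s)$. Choose $\sigma,\gamma\in(0,1)$ with $s\le(1-\gamma)\sigma$. Let $Q$ and $U$ be as in Section 3 for this $\sigma$.

### Step 1: a uniform estimate on a good set

For parameters $b$ and $a$, put $m=m(\varepsilon)=\lceil a/(\tau\varepsilon^2)\rceil$.

Suppose $\varepsilon_i\to0$ and $x_i\in\mathcal M$, and that for each $j$ we eventually have $f_j(x_i)\le\varepsilon_i^{-1/2}$. Then the sequences $(x_i,\vartheta^{\pm1}\varepsilon_i,(m-2)\tau)$ are $a\vartheta^{\pm2}$-admissible. By (2.6) and Proposition 7, every limit point of $\mathbb E_{x_i}e^{sS_m}$ equals
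$$1+ca\Lambda+O(a/b)+o(a)\qquad(a\to0),$$
uniformly in $b$ and in the sequence. So we can fix $b\ge\max(b_0(\sigma),1/\eta)$ and $a\le\eta$ such that, along every such sequence,
$$\limsup|\log\mathbb E_{x_i}e^{sS_m}-ca\Lambda|<\eta a.$$

It follows that some *finite* sum $F=f_0+\dots+f_k$ has the following property. For all small $\varepsilon$,
$$|\log\mathbb E_xe^{sS_m}-ca\Lambda|\le\eta a\qquad\text{for all }x\in\mathcal G:=\{x\in\mathcal M:F(x)\le\varepsilon^{-1/2}\}.\tag{6.1}$$
Indeed, otherwise we could choose for each $k$ a counterexample $(x_k,\varepsilon_k)$ with $\varepsilon_k<1/k$. These would form a sequence of the kind just considered, which is a contradiction.

### Step 2: multiplying the blocks

In this step, constants may depend on all choices made so far, but not on $\varepsilon$. We work on the invariant set $\{x\in\mathcal M:F(x)<\infty\}$. Define
$$Bf(x)=\mathbb E_x[e^{sS_m}f(X_m)],\qquad\text{so that}\qquad B^n1(x)=\mathbb E_xe^{sS_{nm}}.$$
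For $f,f'\ge0$, Hölder's inequality gives
$$B(f^{1-\gamma}f'^{\,\gamma})\le(Q^mf)^{1-\gamma}(P^mf')^\gamma.\tag{6.2}$$
For small $\varepsilon$, Proposition 3 and Lemma 1(b) give
$$Q^m(1+U)\le C(1+U),\qquad BU\le Q^mU\le C\varepsilon(1+U),\qquad P^mF\le\varepsilon F+C.\tag{6.3}$$
On $\mathcal G$ we have $U\le1$ and $P^mF\le C$.

*Lower bound.* We have $\mathbf 1_{\mathcal G^c}\le(\varepsilon^{1/2}F)^\gamma$. By (6.2), $B\mathbf 1_{\mathcal G^c}=O(\varepsilon^{\gamma/2})$ on $\mathcal G$. Together with (6.1), this shows that for small $\varepsilon$,
$$B\mathbf 1_{\mathcal G}\ge e^{a(c\Lambda-2\eta)}\mathbf 1_{\mathcal G}.\tag{6.4}$$

*Upper bound.* Put
$$W=(1+U)^{1-\gamma}(1+\varepsilon^{1/4}F)^\gamma\ge1.$$
We claim that for small $\varepsilon$,
$$BW\le e^{a(c\Lambda+2\eta)}W.\tag{6.5}$$

Everywhere we have $W\le1+U+(1+U)^{1-\gamma}(\varepsilon^{1/4}F)^\gamma$. So on $\mathcal G$, (6.2) and (6.3) give $BW\le B1+O(\varepsilon^{\gamma/4})$. There (6.5) follows from (6.1).

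Off $\mathcal G$ we have $\varepsilon^{1/4}F>\varepsilon^{-1/4}$. Then (6.2) and (6.3) give
$$\frac{BW}W\le C\Big(\frac{2+\varepsilon^{5/4}F}{1+\varepsilon^{1/4}F}\Big)^\gamma\le C(2\varepsilon^{1/4}+\varepsilon)^\gamma.$$
This tends to zero, which proves (6.5).

Now fix $x\in SL_2(\mathbb R)q$. It lies in no $\mathcal N_j$, so $F(x)<\infty$. For small $\varepsilon$ we therefore have $x\in\mathcal G$ and $W(x)\le e^\eta$. Iterating (6.4) and (6.5) gives
$$|\log\mathbb E_xe^{sS_{nm}}-nac\Lambda|\le\eta+2\eta na\qquad\text{for all }n\ge0.\tag{6.6}$$

### Step 3: continuous time

Let
$$m_\pm=m(\vartheta^{\pm1}\varepsilon),\qquad n_-=\Big\lfloor\frac T{m_-\tau}\Big\rfloor,\qquad n_+=\Big\lceil\frac{T+2\tau}{m_+\tau}\Big\rceil.$$
By (2.6),
$$S^{\varepsilon/\vartheta}_{n_-m_-}\le Y_{\varepsilon,T}\le S^{\vartheta\varepsilon}_{n_+m_+}.$$
Since $a\le\eta$ and $\vartheta-1\le\eta$, for small $\varepsilon$ we have $n_\pm a=\varepsilon^2T+O(\eta(1+\varepsilon^2T))$, with an absolute implied constant. As $\eta$ was arbitrary, (6.6) yields
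$$\log\mathbb E_xe^{sY_{\varepsilon,T}}=c\Lambda\varepsilon^2T+o(1+\varepsilon^2T),\tag{6.7}$$
uniformly in $T$, for each $x\in SL_2(\mathbb R)q$.

### Step 4: circles

Cut the circle into $k\ge8$ equal arcs with left endpoints $\theta_j=2\pi j/k$. Define $d\ge0$ by $e^{-2d}=\tan(2\pi/k)$, and put $q_j=g_dr_{\theta_j}q$.

Parametrise the $j$-th arc by $\theta=\theta_j+\varphi$, where $\tan\varphi=e^{-2d}u$ and $u\in[0,1)$. Normalised arc length has density $1+O(k^{-2})$ in $u$. By (2.2),
$$g_tr_\theta q=\check h_{-e^{-2t}\tan\varphi}\;g_{t-d+\log\cos\varphi}\,h_u\,q_j .$$
Let $t\ge0$. With or without the factor $\check h$, this surface can have $\ell<2\varepsilon$ only if $e^{-t}=O_q(\varepsilon)$. At such times that factor changes lengths by a factor $1+O_q(\varepsilon^2)$. So for small $\varepsilon$ and all $T$,
$$Y_{\varepsilon(1-\varepsilon),\,(T-d-1)_+}(q_j,u)\le O_{\varepsilon,T}(\theta)\le Y_{\varepsilon(1+\varepsilon),\,T}(q_j,u).\tag{6.8}$$
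Apply (6.7) to the finitely many $q_j$ and average over $j$. This gives Theorem A with an additional error $O(k^{-2})$. Let $k\to\infty$. ∎

## 7. Proofs of the corollaries

**Corollary B(1).** By Theorem A,
$$\frac1{c\varepsilon^2T}\log\int e^{sO_{\varepsilon,T}}d\nu\to\Lambda(s)\qquad(s<1).$$
For $s\ge1$ the limit is $+\infty$, by monotonicity in $s$ and $\Lambda(1^-)=\infty$. The limit function is lower semicontinuous, finite near 0, differentiable on $(-\infty,1)$ and steep at 1. The Gärtner–Ellis theorem [DZ, Theorem 2.3.6] gives the full large deviation principle, with rate function the Legendre transform $I$.

**Corollary B(2).** We first show that $\mathcal R^+(\varepsilon,\lambda)\le\lambda$. Fix $v\in\mathrm{Hol}(q)$, and put
$$t_0=\max(0,\log(4|v|/\varepsilon)),\qquad t_1=t_0+\lambda T+1.$$
For large $T$ we have $t_1\le T$. If $r_\theta v$ is within angle $\varepsilon e^{-t_1}/(4|v|)$ of the vertical, then $|g_tr_\theta v|<\varepsilon$ throughout $[t_0,t_1]$. These directions have measure at least $C(q,\varepsilon)^{-1}e^{-\lambda T}$, as required.

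It now suffices to treat sequences $\varepsilon_i\to0$ and $\lambda_i$ such that $z_i=\lambda_i/(c\varepsilon_i^2)$ converges to some $z\in[z_0,\infty]$.

Suppose $z<\infty$. For either sign, choose $T_i\ge\varepsilon_i^{-3}$ such that $-T_i^{-1}\log\nu\{O_{\varepsilon_i,T_i}>\lambda_iT_i\}$ is within $\varepsilon_i^3$ of $\mathcal R^\pm(\varepsilon_i,\lambda_i)$. The function $I$ is continuous and increasing on $[\pi/2,\infty)$. So part 1 gives $\mathcal R^\pm/(c\varepsilon_i^2)\to I(z)>0$.

Suppose $z=\infty$. Theorem D gives $\mathcal R^-\ge s\lambda_i-C_s\varepsilon_i^2$ for every $s\in(0,1)$. Hence $\mathcal R^\pm\sim\lambda_i\sim c\varepsilon_i^2I(z_i)$. ∎

**Corollary C(1) and C(2).** By Theorem A, the moment generating functions converge near $s=0$ to $\exp\big(ca(\mathbb Ee^{sL}-1)\big)$. This is the moment generating function of the stated compound Poisson law. For part 2, take $s=-\infty$ and $\varepsilon^2=a/T$. ∎

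**Corollary C(3).** *Upper bound.* Let $\theta\in\mathrm{Bad}(q,\varepsilon)$ and $|\varphi|\le\varepsilon e^{-2T}$. For $0\le t\le T$, the matrix $g_tr_\varphi g_{-t}$ is within $3\varepsilon$ of the identity. So $O_{\varepsilon(1-3\varepsilon),T}(\theta+\varphi)=0$.

Fix $\eta\in(0,c)$ and apply Theorem A with $s=-\infty$. For small $\varepsilon$ and all $T$, the $\varepsilon e^{-2T}$-neighbourhood of $\mathrm{Bad}(q,\varepsilon)$ has measure at most $2e^{-(c-\eta)\varepsilon^2T}$. Hence the upper box dimension, and so the Hausdorff dimension, is at most $1-(c-\eta)\varepsilon^2/2$.

*Lower bound.* Use Section 6 with $s=-\infty$, and start the chain at $q\in\mathcal G$. Retain a $b$-adic interval of length $b^{-nm}$ if, on that interval, $S_{nm}=0$ and $X_m,X_{2m},\dots,X_{nm}\in\mathcal G$. By (6.4), each retained interval has at least $b^me^{-a(c+2\eta)}$ retained children.

Distribute mass equally among retained children. By the mass distribution principle, the limit set has dimension at least
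$$1-\frac{a(c+2\eta)}{m\log b}\ge1-\frac{(c+2\eta)\varepsilon^2}2 .$$
Apart from countably many endpoints, its points $u$ satisfy $S_n=0$ for all $n$. By (2.6), and (6.8) with $k=8$ and $j=0$, they satisfy $\arctan u\in\mathrm{Bad}(q,\varepsilon/\vartheta^2)$ when $\varepsilon$ is small. Since $\vartheta\le1+\eta$ and $\eta$ is arbitrary, the lower bound follows. ∎
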